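\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{mainthm}{Theorem 1}
\newtheorem*{secondthm}{Theorem 2}
\newtheorem*{corone}{Corollary 1}
\newtheorem*{cortwo}{Corollary 2}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hel}{\operatorname{hel}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Frame Flow Ergodicity without Pinching in Analytic Conformal Classes of Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves Brin's holonomy conjecture for every smooth, negatively curved metric on a closed four-manifold whose conformal class is real analytic: the frame flow is ergodic unless a finite cover is K\"ahler. No pinching is assumed, and the conformal factor is an arbitrary smooth function. Hyperbolic rank rigidity for these metrics follows, with no requirement that the distinguished curvature be extremal. The proof passes from an invariant of the frame flow to a Killing spinor, which depends only on the conformal class. An integral inequality, applied to the factors of this spinor, bounds their number by two, whereas a spinor coming from the frame flow of a non-K\"ahler metric has at least three.
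\end{abstract}

\section{Introduction}

The ergodic theory of frame flows in negative curvature was developed by Brin (see \cite{Brin}). Brin and Gromov \cite{BG} showed that the frame flow of a closed, negatively curved manifold is ergodic in every odd dimension other than 7. In even dimensions K\"ahler manifolds are counterexamples, and Brin made two conjectures to the effect that holonomy is the only obstruction. The first (\cite{Brin} Conjecture 2.6) predicts ergodicity under strict $1/4$-pinching. After work of Brin and Karcher \cite{BK}, Burns and Pollicott \cite{BP}, and Ceki\'c, Lefeuvre, Moroianu and Semmelmann \cite{CLMS}, it was proved in a recent preprint of Zhang and Zhang \cite{ZZ}. The second (\cite{Brin} Conjecture 2.9), which we call the holonomy conjecture, predicts ergodicity whenever the holonomy group is $SO(n)$, with no pinching at all. (Both conjectures also predict the Bernoulli property; we are concerned only with ergodicity.)

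The results just cited for even dimensions all require pinched curvature. In this paper we remove that requirement in dimension four, at the cost of a regularity assumption on the conformal class. Call a smooth metric \emph{conformally analytic} if, for some real analytic structure on the manifold, it is locally a smooth positive multiple of a real analytic metric.

\begin{mainthm}
Let $M$ be a closed, connected, oriented four-manifold with a smooth, conformally analytic metric of negative sectional curvature. Then the frame flow of $M$ is ergodic if and only if no finite Riemannian cover of $M$ is K\"ahler. In particular, it is ergodic if the holonomy group is $SO(4)$.
\end{mainthm}

Here a K\"ahler structure may induce either orientation. The theorem applies to \emph{every} negatively curved metric in a dense set of conformal classes, which includes the conformally flat and the conformally Einstein ones \cite{DK}. Even in the conformal class of a hyperbolic metric, the pinching of a negatively curved metric can be arbitrarily bad. We do not settle the conjecture for non-analytic conformal classes, or in higher dimensions; see Section \ref{sec:conclusion}.

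Fundamental groups of closed hyperbolic four-manifolds are not K\"ahler groups \cite{CT}, so Theorem 1 gives at once

\begin{corone}
If $M$ is as in Theorem 1 and is homotopy equivalent to a real hyperbolic manifold, then its frame flow is ergodic.
\end{corone}

Our starting point was the work of Constantine \cite{Con}, who used frame flow dynamics to prove hyperbolic rank rigidity in odd dimensions and, under strong pinching, in even ones. His theorem differs from those of Hamenst\"adt \cite{Ham} and of Connell, Nguyen and Spatzier \cite{CNS} in that the distinguished curvature need not be a curvature bound, and he pointed out that better ergodicity results would extend it. Theorem 1 yields

\begin{cortwo}
Let $M$ be as in Theorem 1. If every geodesic carries a parallel normal field which spans with its velocity a plane of curvature $-a^2$, then $M$ is locally symmetric.
\end{cortwo}

Theorem 1 is deduced from a result on Killing spinors. A Killing spinor of bidegree $(r,s)$ is a field of polynomials $P(x)$, of degree $r$ in a positive spinor and degree $s$ in a negative spinor, which is constant along complex null geodesics. We call $\hel P=r-s$ its \emph{helicity}. Precise definitions are given in Section \ref{sec:background}.

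\begin{secondthm}
Let $M$ be as in Theorem 1. There is a real number $\tau$ with the following property. If $P$ is a nonzero Killing spinor, then for almost every $x\in M$ each irreducible factor $E$ of $P(x)$ satisfies $\tau\cdot\hel E>0$. In particular, $P(x)$ has at most $|\hel P|$ irreducible factors, counted with multiplicity.
\end{secondthm}

The bound is attained by the powers of a K\"ahler form. When $r=s$, Killing spinors are trace-free conformal Killing tensors, and their vanishing in negative curvature is due to Dairbekov and Sharafutdinov \cite{DS}.

The proof runs as follows. As in \cite{CLMS} and \cite{ZZ}, failure of ergodicity gives a vector field which is parallel along geodesics and polynomial in the velocity. Those papers apply the Pestov identity to its leading term and use pinching to control the curvature of the coefficient bundle. We instead factor the leading term. In Section \ref{sec:inequality} we prove a logarithmic Pestov inequality which applies to the individual factors. It uses the Finsler--Thorpe trick, which was combined with the Bochner technique by Bettiol and Mendes \cite{BM}. In Section \ref{sec:factors} we show that the factors fit together globally and prove Theorem 2; this is the only place where conformal analyticity is needed. In Section \ref{sec:main} we show that a counterexample to Theorem 1 would have a Killing spinor of helicity $\pm2$ with three or more factors. Thus the fact that helicity is an integer takes the place of pinching.

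\section{Notation and background}\label{sec:background}

\subsection{Notation}

We use the following notation throughout.

\begin{itemize}
\item $(M,g)$: a closed, connected, oriented, negatively curved four-manifold. The metric $\langle\cdot,\cdot\rangle$ is extended complex bilinearly, and $q(v)=\langle v,v\rangle$.
\item $\Lambda^\pm$: the $\pm1$ eigenbundles of the Hodge star $*$ on $\Lambda^2TM$.
\item $\cR$: the curvature operator. The sectional curvature of the plane with orthonormal basis $e_1,e_2$ is $\langle\cR(e_1\wedge e_2),e_1\wedge e_2\rangle$.
\item $FM$: the bundle of oriented orthonormal frames $e=(e_1,\dots,e_4)$, with fibers $F_x$. We integrate over $FM$ using Riemannian volume on $M$ and Haar probability measure on the fibers.
\item $H_i$: the vector field on $FM$ given by parallel translation in the direction $e_i$. The frame flow is the flow of $H_1$.
\item $V_{ij}=-V_{ji}$: the vertical field with $V_{ij}e_i=e_j$ and $V_{ij}e_j=-e_i$ which fixes the other two vectors.
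\item $X=H_1+iH_2$.
\end{itemize}

The fields $H_i$ and $V_{ij}$ preserve the measure. For $B\in\Lambda^2T_xM$ put $B_{ij}=\langle B,e_i\wedge e_j\rangle$ and
\[
Y_B=\sum_{i<j}B_{ij}V_{ij}.
\]
This vector field on $F_x$ rotates all frames by the one-parameter subgroup of $SO(T_xM)$ generated by $B$. It therefore preserves the measure and commutes with every $V_{ij}$. At the frame $e$, the structure equation of the connection reads
\begin{equation}\label{eq:bracket}
[H_1,H_2]=Y_{\cR(e_1\wedge e_2)}.
\end{equation}

\subsection{Background}

Locally on $M$ there are spinor bundles $S^\pm$ of complex rank two, with
\[
T_\C M=S^+\otimes S^-,\qquad \Lambda^\pm_\C=\operatorname{Sym}^2S^\pm .
\]
The null vectors are the products $\pi\otimes\pi'$, so the quadric $\{q=0\}\subset\mathbb P^3$ is $\mathbb P^1\times\mathbb P^1$. With these identifications suitably normalized, a frame $e$ determines a pair of unit spinors $(\pi,\pi')$, up to a common sign, by
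\begin{equation}\label{eq:spinors}
\begin{gathered}
\ell:=e_1+ie_2=\pi\otimes\pi',\\
\zeta_+:=\ell\wedge(e_3+ie_4)=\pi^2,\qquad
\zeta_-:=\ell\wedge(e_3-ie_4)=\pi'^{\,2}.
\end{gathered}
\end{equation}

By a \emph{form of bidegree $(r,s)$} we mean a polynomial $G(\pi,\pi')$ which is homogeneous of degree $r$ in $\pi$ and $s$ in $\pi'$, or a smooth field of such polynomials. Its helicity $\hel G=r-s$ is additive under products. If $r+s$ is even, $G$ is a polynomial in the components of $\ell$, $\zeta_+$ and $\zeta_-$. It is then a function on $FM$, and no global spin structure is involved. Such a function satisfies
\begin{equation}\label{eq:vertical}
\begin{gathered}
V_{2k}G=iV_{1k}G\quad(k=3,4),\\
(V_{12}+V_{34})G=-irG,\qquad (V_{12}-V_{34})G=-isG,
\end{gathered}
\end{equation}
as one checks on $\ell$ and $\zeta_\pm$. The vector field $X$ acts on forms by
\[
(XG)(\pi,\pi')=(\nabla_{\pi\otimes\pi'}G)(\pi,\pi').
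\]
Locally this formula makes sense in all bidegrees, and defines a derivation which raises bidegree by $(1,1)$.

\begin{defn}
A \emph{Killing spinor} is a smooth form $P$ on $M$ of bidegree $(r,s)$, with $r+s$ even, such that $XP=0$.
\end{defn}

We use the following three results. The first comes from Brin's transitivity group and the finite degree theorem of Guillarmou, Paternain, Salo and Uhlmann.

\begin{thm}[\cite{CLMS} Theorem 3.8, \cite{GPSU} Theorem 4.1; see also \cite{ZZ} Proposition 2.1(i)]\label{thm:field}
Suppose the frame flow of $M$ is not ergodic. After passing to a finite cover, there is a smooth assignment of a unit vector $u(v)\perp v$ to each unit tangent vector $v$, such that $u(\dot\gamma)$ is parallel along every geodesic $\gamma$. Moreover, $u$ is an odd polynomial in $v$ of bounded degree.
\end{thm}

\begin{thm}[Finsler--Thorpe; see \cite{BM} Proposition 6.1, applied to $-\cR$]\label{thm:thorpe}
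There are a continuous function $f$ on $M$ and a constant $c>0$ such that $\cR\le -c\,\mathrm{Id}+f*$.
\end{thm}

\begin{thm}[Brin--Gromov \cite{BG}]\label{thm:unitary}
On a closed, negatively curved K\"ahler manifold of complex dimension two, the flow on unitary frames $(v,Jv,w,Jw)$ is ergodic.
\end{thm}

The last of these is needed only for Corollary 2. We fix $f$ and $c$, and set
\[
\tau=\int_M f .
\]

\subsection{An algebraic lemma}

The next lemma concerns a single tangent space. It will supply the factors that contradict Theorem 2.

\begin{lemma}\label{lemma:three}
Let $A$ be a homogeneous polynomial map of even degree $d>0$ from $T_xM\otimes\C$ to $\Lambda_\C^\pm$, with $\langle A,A\rangle=q^d$. If the form $P=\langle A(\ell),\zeta_\pm\rangle$ is nonzero, then it has at least three irreducible factors, counted with multiplicity.
\end{lemma}

\begin{proof}
We take the minus sign; the other case is symmetric. Let $A_1,A_2,A_3$ be the components of $A$ in an orthonormal basis. The matrix
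\[
\begin{pmatrix}q^{d/2}+A_3&A_1-iA_2\\ A_1+iA_2&q^{d/2}-A_3\end{pmatrix}
\]
is nonzero and has determinant zero. By unique factorization it is the product of a column and a row of homogeneous polynomials, whose degrees add up to $d$. One of the two has positive degree, so its two entries vanish together on some curve in $\mathbb P^3$. The whole matrix vanishes on this curve. Thus the quadric $\{q=0\}$ contains a curve on which $A=0$.

Now regard $A(\pi\otimes\pi')\in\operatorname{Sym}^2S^-$ as a symmetric $2\times2$ matrix of forms. It is nonzero because $P$ is, and its determinant vanishes because $\langle A,A\rangle=0$ on null vectors. Let $F$ be the greatest common divisor of its entries. After division by $F$ the diagonal entries are coprime and their product is a square, so
\[
A(\pi\otimes\pi')=F\cdot\phi^2,
\]
where $\phi$ is an $S^-$-valued form with coprime components. Such a $\phi$ has only finitely many zeros on $\mathbb P^1\times\mathbb P^1$. By the first paragraph, $F$ is therefore not constant. Finally, up to a nonzero constant,
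\[
P=F\cdot(\phi\wedge\pi')^2,
\]
and $\phi\wedge\pi'$ is a nonzero form of positive degree in $\pi'$.
\end{proof}

\section{A logarithmic Pestov inequality}\label{sec:inequality}

A factor $G$ of a Killing spinor is determined only up to a function on $M$, and it satisfies only an equation $XG=\alpha G$. Polynomials of this kind go back to Darboux; see \cite{Kru}, where they are called relative Killing tensors. We have no control over $\alpha$, so the usual $L^2$ identity gives nothing. The identity below concentrates on the zero set of $G$, where $\alpha$ drops out. In this section the metric need only be smooth.

\begin{prop}\label{prop:inequality}
Let $L\to M$ be a Hermitian line bundle with a unitary connection. Let $G$ be a smooth $L$-valued form of bidegree $(r,s)$, with $r+s$ even and $G(x)\neq0$ for almost every $x$. Suppose that $XG=\alpha G$ for a smooth function $\alpha$ on $FM$. Then
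\[
(r-s)\,\tau\ \ge\ c\,(r+s)\operatorname{vol}(M).
\]
\end{prop}

\begin{proof}
Derivatives of $G$ are taken with the pulled back connection, whose curvature we write as $i\Theta$. Let $(\cdot,\cdot)$ be the Hermitian product of $L$, linear in the first slot. For $\eps>0$ define two functions and a real one-form on $FM$ by
\[
\rho=\frac{|G|^2}{|G|^2+\eps},\qquad
\kappa=\frac{2\eps}{(|G|^2+\eps)^2},\qquad
\eta(U)=\frac{\im(UG,G)}{|G|^2+\eps}.
\]
In a unitary trivialization with connection $d+i\theta$ we have $\eta=\rho\,(d\arg G+\theta)$ wherever $G\ne0$. Differentiating gives
\begin{equation}\label{eq:deta}
d\eta(U,W)=\kappa\im(WG,UG)+\rho\,\Theta(U,W).
\end{equation}
As $\eps\to0$, we have $\rho\to1$ almost everywhere and $\kappa|G|^2\to0$ everywhere, both boundedly. In particular,
\begin{equation}\label{eq:small}
\int_{FM}\kappa|G|^2\longrightarrow0.
\end{equation}
We will estimate $I_\eps=\int_{FM}d\eta(H_1,H_2)$ from both sides.

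\medskip
\noindent\textbf{Step 1: the lower bound.} Put $\bar X=H_1-iH_2$. Then
\[
4\im(H_2G,H_1G)=|\bar XG|^2-|XG|^2\ge-|\alpha|^2|G|^2.
\]
Also, $\Theta(e_1,e_2)$ has mean zero on every fiber. So (\ref{eq:deta}) and (\ref{eq:small}) give
\begin{equation}\label{eq:lower}
\liminf_{\eps\to0}I_\eps\ge0.
\end{equation}

\noindent\textbf{Step 2: reduction to the fibers.} For $B\in\Lambda^2T_xM$ consider the gradient of the function $B_{12}$ on $F_x$:
\[
Z_B=\sum_{i<j}(V_{ij}B_{12})V_{ij}=\sum_{k=3,4}\bigl(B_{1k}V_{2k}-B_{2k}V_{1k}\bigr).
\]
Its divergence is $\sum_{i<j}V_{ij}^2B_{12}=-4B_{12}$. Since $B$ is fixed by the rotations it generates, $Y_BB_{12}=0$, and hence $[Y_B,Z_B]=0$. Integration by parts gives
\[
\int_{F_x}d\eta(Y_B,Z_B)=-\int_{F_x}Z_B\bigl(\eta(Y_B)\bigr)=-4\int_{F_x}B_{12}\,\eta(Y_B).
\]
Let $B$ run over an orthonormal eigenbasis of $\cR_x$, with eigenvalues $\lambda_B$. By (\ref{eq:bracket}), $[H_1,H_2]=\sum_B\lambda_BB_{12}Y_B$ on $F_x$. Since the $H_i$ preserve the measure,
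\begin{equation}\label{eq:fibers}
I_\eps=-\int_{FM}\eta([H_1,H_2])=\frac14\int_M\sum_B\lambda_B\int_{F_x}d\eta(Y_B,Z_B).
\end{equation}

Set $N_B=\sum_{k=3,4}(B_{1k}+iB_{2k})V_{1k}G$. By (\ref{eq:vertical}),
\[
Z_BG=iN_B,\qquad Y_BG=N_B+(B_{12}V_{12}+B_{34}V_{34})G=N_B+O(|G|).
\]
The form $\Theta$ vanishes on vertical vectors. So for $|B|=1$,
\begin{equation}\label{eq:YZ}
d\eta(Y_B,Z_B)=\kappa|N_B|^2+O\bigl(\kappa|N_B||G|\bigr),
\end{equation}
with a constant depending only on $r$ and $s$.

\medskip
\noindent\textbf{Step 3: two traces.} The formula $Q_x(B)=\int_{F_x}\kappa|N_B|^2$ defines a nonnegative quadratic form on $\Lambda^2T_xM$. We claim that its traces over $\Lambda^+$ and $\Lambda^-$ are
\begin{equation}\label{eq:traces}
\tr_+Q_x=2r\int_{F_x}\rho,\qquad \tr_-Q_x=2s\int_{F_x}\rho.
\end{equation}
Let $U=V_{13}-V_{24}$ and $W=V_{14}+V_{23}$. Then $[U,W]=2(V_{12}+V_{34})$, and $WG=iUG$ by (\ref{eq:vertical}). At a given frame, compute the trace of $B\mapsto|N_B|^2$ over $\Lambda^+$ in the basis
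\[
\frac{e_1\wedge e_2+e_3\wedge e_4}{\sqrt2},\qquad
\frac{e_1\wedge e_3-e_2\wedge e_4}{\sqrt2},\qquad
\frac{e_1\wedge e_4+e_2\wedge e_3}{\sqrt2}.
\]
The result is $\frac12|UG|^2+\frac12|WG|^2=|UG|^2$. Therefore
\[
\tr_+Q_x=\int_{F_x}\kappa|UG|^2=\int_{F_x}d\eta(U,W)=-\int_{F_x}\eta([U,W])=2r\int_{F_x}\rho .
\]
The same computation with $U=V_{13}+V_{24}$ and $W=V_{23}-V_{14}$ gives the second trace.

\medskip
\noindent\textbf{Step 4: the upper bound.} By (\ref{eq:traces}), $Q_x$ is bounded independently of $x$ and $\eps$. The Cauchy--Schwarz inequality and (\ref{eq:small}) then show that the error term of (\ref{eq:YZ}) contributes $o(1)$ to (\ref{eq:fibers}). Since $Q_x\ge0$, Theorem \ref{thm:thorpe} gives
\begin{align*}
I_\eps&=\frac14\int_M\tr(\cR Q)+o(1)\\
&\le\frac14\int_M\Bigl(-c\,(\tr_+Q+\tr_-Q)+f\,(\tr_+Q-\tr_-Q)\Bigr)+o(1).
\end{align*}
The right side tends to $\frac12\bigl(-c(r+s)\operatorname{vol}(M)+(r-s)\tau\bigr)$. Comparing with (\ref{eq:lower}) proves the Proposition.
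\end{proof}

\section{Killing spinors and their factors}\label{sec:factors}

From now on $g$ is conformally analytic. We wish to apply Proposition \ref{prop:inequality} to a factor of a Killing spinor, so we must choose that factor smoothly over all of $M$, including the points where factors collide.

\subsection{Conformal invariance}

The conformal invariance of the Killing spinor equation is classical; we recall it in our notation. Write $g=e^{2\varphi}g_0$ on an open set, with $g_0$ analytic. Identify the frames of $g$ and $g_0$ by rescaling, and mark objects belonging to $g_0$ with a superscript $0$. The formula for the change of the Levi-Civita connection gives
\[
e^\varphi H_i=H_i^0+\sum_{j\ne i}d\varphi(e^0_j)V_{ij}.
\]
By (\ref{eq:vertical}), a form $G$ of bidegree $(r,s)$ is annihilated by $V_{1k}+iV_{2k}$ for $k=3,4$, and $V_{12}G=-\frac i2(r+s)G$. Hence
\begin{equation}\label{eq:conformal}
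e^\varphi XG=X^0G-\tfrac12(r+s)\,d\varphi(\ell^0)\,G.
\end{equation}

Call a form analytic if its coefficients in an analytic $g_0$-orthonormal frame field are real analytic. Two choices of $g_0$ differ by an analytic factor, so they give the same notion.

\begin{lemma}\label{lemma:analytic}
A Killing spinor $P$ is locally a smooth positive multiple of an analytic form annihilated by $X^0$. If $P$ is not identically zero, then $P(x)\neq0$ for almost every $x$.
\end{lemma}

\begin{proof}
By (\ref{eq:conformal}), $X^0$ annihilates $e^{-(r+s)\varphi/2}P$. On the coefficients of a form, $X^0$ is a first order operator with analytic coefficients. Its symbol at a covector $\xi\ne0$ is multiplication by the nonzero polynomial $\xi(\pi\otimes\pi')$, which is injective. So $(X^0)^*X^0$ is an elliptic system with analytic coefficients, and its solutions are analytic \cite{MN}. The last statement follows since $M$ is connected.
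\end{proof}

\subsection{Proof of Theorem 2}

Let $P$ be a nonzero Killing spinor. Call a form $E$ \emph{bad} if $\tau\cdot\hel E\le0$. Whenever $P(x)\ne0$, let $D(x)$ be the product of the bad irreducible factors of $P(x)$, with their multiplicities. It is defined up to a scalar. We must show that it has degree zero for almost every $x$.

\medskip
\noindent\textbf{Local construction.} Fix $x_0\in M$, and let $\cO$ be the ring of germs at $x_0$ of complex-valued real analytic functions. Both $\cO$ and the polynomial ring $\cO[\pi,\pi']$ in the four spinor coordinates are unique factorization domains. Rescale $P$ as in Lemma \ref{lemma:analytic} and write
\[
P=b_0\,P_1^{m_1}\cdots P_k^{m_k},
\]
where $b_0\in\cO$ and the $P_i$ are pairwise non-associated irreducible forms of positive degree. As $X^0$ is a derivation and $X^0P=0$, reduction modulo $P_i^{m_i}$ shows that $P_i$ divides $X^0P_i$. Let $G_0$ be the product of those $P_i^{m_i}$ for which $P_i$ is bad. Then
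\begin{equation}\label{eq:darboux}
X^0G_0=\alpha_0G_0
\end{equation}
for an analytic form $\alpha_0$ of bidegree $(1,1)$.

By Gauss's lemma, the coefficients of $G_0$ have no common factor in $\cO$. Equivalently, the common zero set of their holomorphic extensions has codimension at least two near $x_0$. So, on a small enough neighborhood of $x_0$, their germs have no common factor at any point.

We next compare $G_0$ with $D$. Let $R\subset\cO$ be the $\C$-algebra generated by the coefficients of the $P_i$. Each $P_i$ is irreducible over the fraction field of $R$. Over an algebraic closure of that field, its irreducible factors are therefore Galois conjugate. They all have the same bidegree $(r_i,s_i)$, and the bidegree of $P_i$ is a positive multiple of this one. By the Bertini--Noether theorem (\cite{FJ} Proposition 9.4.3), absolute irreducibility is preserved by all specializations outside a proper algebraic subset. So there is a nonzero $b\in R$ such that, for $x$ near $x_0$ with $b(x)\neq0$, every irreducible factor of $P_i(x)$ has bidegree $(r_i,s_i)$. These factors are bad exactly when $P_i$ is. Thus $G_0(x)$ is proportional to $D(x)$ off the zero set of $b_0b$, which is closed, nowhere dense and of measure zero.

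\medskip
\noindent\textbf{Gluing.} Let $G_0$ and $G_1$ be constructed in this way on overlapping neighborhoods. On a dense open subset of the overlap both are proportional to $D$. They therefore have the same bidegree, and their ratio is locally a quotient of analytic functions of $x$. Neither has a common factor in its coefficients at any point, so this ratio is analytic and nowhere zero.

The squares $G_0^2$, which are independent of the local choice of spin structure, thus define a form $G$ on all of $M$ with values in a line bundle $L$. It is nonzero almost everywhere. Its bidegree $(r,s)$ is constant since $M$ is connected, and is twice that of $D(x)$ for almost every $x$. Give $L$ any Hermitian metric and unitary connection. By (\ref{eq:darboux}) and (\ref{eq:conformal}), $XG=\alpha G$ for a smooth function $\alpha$ on $FM$.

Since $G$ is a product of bad forms, $(r-s)\tau\le0$. Proposition \ref{prop:inequality} now forces $r+s=0$. Hence, for almost every $x$, no irreducible factor of $P(x)$ is bad. The helicities of these factors are then nonzero integers of one sign whose sum is $\hel P$, so there are at most $|\hel P|$ of them. \qed

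\section{The frame flow and Killing spinors}\label{sec:main}

\subsection{Proof of the main theorem}

Suppose first that a finite cover of $M$ is K\"ahler, with K\"ahler form $\omega$ in $\Lambda^+$, say. On the universal cover, the parallel sections of $\Lambda^+$ are the multiples of $\omega$; otherwise $\Lambda^+$ would be flat and the Ricci curvature would vanish. So $\omega$ is defined on $M$ up to sign. The function $\langle\omega,e_1\wedge e_2\rangle^2$ on $FM$ is continuous, nonconstant and invariant under the frame flow, which is therefore not ergodic.

Conversely, suppose that the frame flow is not ergodic. Pass to the finite cover of Theorem \ref{thm:field}, which again satisfies our hypotheses, and call it $M$. For a unit vector $v$ put
\[
A^\pm(v)=\sqrt2\,\bigl(v\wedge u(v)\bigr)^\pm\in\Lambda^\pm .
\]
These are unit bivectors, because $v\wedge u(v)$ is decomposable of length one. They are parallel along geodesics and are even polynomials in $v$. Extend $A^\pm$ to a field of homogeneous polynomials on $TM$, with smooth coefficients, of the least possible even degree $d_\pm$. Then
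\begin{equation}\label{eq:A}
\langle A^\pm(v),A^\pm(v)\rangle=q(v)^{d_\pm},\qquad(\nabla_vA^\pm)(v)=0.
\end{equation}
These are polynomial identities, so they hold for complex $v$ too. The function $A^\pm(\ell)$ on $FM$ is not identically zero, since otherwise we could divide $A^\pm$ by $q$ and lower its degree.

If $d_+=0$ or $d_-=0$, the corresponding $A^\pm$ is a parallel unit section of $\Lambda^\pm$, and $M$ is K\"ahler. So suppose that both degrees are positive. By (\ref{eq:A}),
\[
P^+=\langle A^+(\ell),\zeta_+\rangle\quad\text{and}\quad P^-=\langle A^-(\ell),\zeta_-\rangle
\]
are Killing spinors, of bidegrees $(d_++2,d_+)$ and $(d_-,d_-+2)$. If either were not identically zero, then at almost every point it would have at most two irreducible factors by Theorem 2, and at least three by Lemma \ref{lemma:three}. Hence $P^+=P^-=0$.

Thus $A^\pm(\ell)$ and $\zeta_\pm$ are orthogonal null vectors in the three-dimensional space $\Lambda^\pm_\C$, and so they are proportional:
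\[
A^\pm(\ell)=p^\pm\zeta_\pm,\qquad p^\pm=\tfrac14\langle A^\pm(\ell),\bar\zeta_\pm\rangle .
\]
The functions $p^\pm$ are smooth and not identically zero, and $Xp^\pm=0$ by (\ref{eq:A}). By (\ref{eq:spinors}) the components of $\zeta_\pm$ have no common factor, so $p^\pm$ is a polynomial in $(\pi,\pi')$. Therefore $p^+$ and $p^-$ are nonzero Killing spinors of bidegrees $(d_+-2,d_+)$ and $(d_-,d_--2)$. Their helicities are $-2$ and $2$. Theorem 2 gives both $\tau<0$ and $\tau>0$, and this contradiction proves Theorem 1. \qed

\subsection{Proof of Corollary 2}

We use the dense orbit argument described in \cite{Con}. If the frame flow is ergodic, choose a frame with dense orbit. The distinguished field along its geodesic, normalized to unit length, has constant components in this frame. After a fixed rotation of $e_2,e_3,e_4$ we may take it to be $e_2$. By density every plane has curvature $-a^2$.

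Otherwise, by Theorem 1, we may pass to a cover and assume that $M$ is K\"ahler, with the complex orientation. The same argument, using Theorem \ref{thm:unitary}, gives an angle $\theta$ such that
\[
K(v,\cos\theta\,Jv+\sin\theta\,w)=-a^2
\]
for all unitary frames $(v,Jv,w,Jw)$, where $K$ denotes sectional curvature.

If $\sin\theta=0$, the holomorphic sectional curvature is constant. If $\sin\theta\cos\theta\ne0$, replacing $w$ by $-w$ shows that $\langle\cR(v\wedge Jv),v\wedge w\rangle=0$ for all $w\perp v,Jv$. This says that every $v$ is a critical point of the holomorphic sectional curvature on its unit sphere, so that curvature is again constant, by Schur's lemma. In both cases $M$ is complex hyperbolic.

Finally, let $\cos\theta=0$. Then all Lagrangian planes have curvature $-a^2$. These planes are the bivectors $(\sigma^++\sigma^-)/\sqrt2$ with $\sigma^\pm\in\Lambda^\pm$ of unit length and $\sigma^+$ orthogonal to the K\"ahler form. For a K\"ahler metric $\cR\sigma^+=0$, so $\langle\cR\sigma^-,\sigma^-\rangle=-2a^2$ for every unit $\sigma^-$. Thus $M$ is a self-dual K\"ahler surface of constant scalar curvature, and such a surface is locally symmetric \cite{Der}. \qed

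\section{Conclusion}\label{sec:conclusion}

We end by noting what is left open. For an arbitrary smooth, negatively curved metric in dimension four, Lemma \ref{lemma:three}, Proposition \ref{prop:inequality} and the construction of $P^\pm$ remain valid. What is missing is the gluing argument of Section \ref{sec:factors}: a smooth family of reducible polynomials need not have a smooth factorization, and the bidegrees of its factors may change from one open set to another. We do not know how to exclude this for Killing spinors.

In higher dimensions the obstacle is different. The null quadric is no longer a product, and the leading term of an invariant section need not vanish on a hypersurface in it. The holonomy conjecture in dimension 7 and in even dimensions from 6 on will need a further idea.

\begin{thebibliography}{99}

\bibitem{BM} R. Bettiol and R. Mendes, \emph{Sectional curvature and Weitzenb\"ock formulae}, arXiv:1708.09033.

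\bibitem{Brin} M. Brin, \emph{Ergodic theory of frame flows}, in Ergodic Theory and Dynamical Systems II, Progr. Math. 21, Birkh\"auser, 1982, 163--183.

\bibitem{BG} M. Brin and M. Gromov, \emph{On the ergodicity of frame flows}, Invent. Math. 60 (1980), 1--7.

\bibitem{BK} M. Brin and H. Karcher, \emph{Frame flows on manifolds with pinched negative curvature}, Compositio Math. 52 (1984), 275--297.

\bibitem{BP} K. Burns and M. Pollicott, \emph{Stable ergodicity and frame flows}, Geom. Dedicata 98 (2003), 189--210.

\bibitem{CT} J. Carlson and D. Toledo, \emph{Harmonic mappings of K\"ahler manifolds to locally symmetric spaces}, Publ. Math. IH\'ES 69 (1989), 173--201.

\bibitem{CLMS} M. Ceki\'c, T. Lefeuvre, A. Moroianu and U. Semmelmann, \emph{On the ergodicity of the frame flow on even-dimensional manifolds}, Invent. Math. (2024), arXiv:2111.14811.

\bibitem{CNS} C. Connell, T. Nguyen and R. Spatzier, \emph{Hyperbolic rank rigidity for manifolds of $\frac14$-pinched negative curvature}, arXiv:1705.02437.

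\bibitem{Con} D. Constantine, \emph{2-frame flow dynamics and hyperbolic rank rigidity in nonpositive curvature}, arXiv:0705.1853.

\bibitem{DS} N. Dairbekov and V. Sharafutdinov, \emph{On conformal Killing symmetric tensor fields on Riemannian manifolds}, arXiv:1103.3637.

\bibitem{Der} A. Derdzi\'nski, \emph{Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. 49 (1983), 405--433.

\bibitem{DK} D. DeTurck and J. Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981), 249--260.

\bibitem{FJ} M. Fried and M. Jarden, \emph{Field Arithmetic}, third edition, Springer, 2008.

\bibitem{GPSU} C. Guillarmou, G. Paternain, M. Salo and G. Uhlmann, \emph{The X-ray transform for connections in negative curvature}, Comm. Math. Phys. 343 (2016), 83--127.

\bibitem{Ham} U. Hamenst\"adt, \emph{A geometric characterization of negatively curved locally symmetric spaces}, J. Differential Geom. 34 (1991), 193--221.

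\bibitem{Kru} B. Kruglikov, \emph{Rational first integrals and relative Killing tensors}, arXiv:2412.04151.

\bibitem{MN} C. Morrey and L. Nirenberg, \emph{On the analyticity of the solutions of linear elliptic systems of partial differential equations}, Comm. Pure Appl. Math. 10 (1957), 271--290.

\bibitem{ZZ} H. Zhang and S. Zhang, \emph{Pinching and tensorial rigidity for ergodicity of frame flows}, arXiv:2608.09600.

\end{thebibliography}

\end{document}
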